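\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\Exp}{\mathsf{E}}
\newcommand{\Pois}{\mathcal{P}}
\newcommand{\wrt}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Carleson measures on the bidisc]
{Carleson measures for holomorphic Hardy spaces on the bidisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Chang's open set condition is not necessary for the Carleson embedding of the holomorphic Hardy space $H^p$ of the polydisc, for any $p$, and that the class of Carleson measures increases strictly with $p$.
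\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Carleson measures have been a basic tool of function theory since the solution of the corona problem \cite{Ca1}.
On the disc, the Hardy space $H^p$ embeds in $L^p(\mu)$ exactly when $\mu$ satisfies a box condition.
This condition does not depend on $p$, and it also governs the embedding of harmonic functions.

On the bidisc, Carleson \cite{Ca2} showed that the box condition is not sufficient, and Chang \cite{Ch} found its replacement for biharmonic functions; see also \cite{Fe}.
For $z=\varrho\exp(2\pi i x)\in\D$, let $I(z)\subseteq\T=\R/\Z$ be the arc of points at distance less than $1-\varrho$ from $x$.
For an open set $U\subseteq\T^2$, let $T(U):=\{z\in\D^2\colon I(z_1)\times I(z_2)\subseteq U\}$.
Chang proved that the Poisson integral maps $L^2(\T^2)$ into $L^2(\mu)$ if and only if
\begin{equation}\label{eq:Chang}
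\mu(T(U))\le C|U| \qquad\text{for all open } U\subseteq\T^2 .
\end{equation}
It follows that \eqref{eq:Chang} is sufficient for the embedding of every holomorphic Hardy space $H^p(\D^2)$.

Is \eqref{eq:Chang} also necessary?
The one-variable proofs of necessity use outer functions or reproducing kernels, and neither can be fitted to a general open subset of $\T^2$.
Mozolyako, Psaromiligkos, Volberg and Zorin-Kranich \cite[Section 2]{MPVZ} record the question as open in every dimension greater than one, and expect a positive answer.
For the Dirichlet space, the corresponding problem has now been solved in all dimensions \cite{MPVZ,PP}, by a reduction to positive kernels that is not available for Hardy spaces.
Related work on Carleson sequences and interpolation in $H^p$ of the polydisc may be found in \cite{CDH}.

We show that the answer is negative for every $p$, and we determine how the embedding property can depend on $p$.
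For a finite positive Borel measure $\mu$ on $\D^n$ and $0<p<\infty$, define
\[
C_p(\mu):=\sup\Bigl\{\int_{\D^n}|F|^p\wrt\mu\colon F\in H^p(\D^n),\ \|F\|_p\le1\Bigr\}.
\]
We call $\mu$ a Carleson measure for $H^p$ when $C_p(\mu)$ is finite.

\begin{theorem}\label{thm:main}
Let $n\ge2$.
\begin{enumerate}
\item There is a measure on $\D^n$ that is a Carleson measure for $H^p$ for all $p\in(0,\infty)$, and does not satisfy Chang's condition.
\item For each $p_0\in(0,\infty)$, there are measures $\mu$ and $\mu'$ on $\D^n$ such that
\[
C_p(\mu)<\infty\iff p\ge p_0
\qquad\text{and}\qquad
C_p(\mu')<\infty\iff p>p_0 .
\]
\end{enumerate}
\end{theorem}

On the bidisc, the set of $p$ for which $C_p(\mu)$ is finite is always a half-line or empty (Corollary \ref{cor:monotone}), so the theorem says that every half-line occurs.
The embedding property also detects the complex structure.

\begin{corollary}\label{cor:reflection}
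The class of Carleson measures for $H^2(\D^2)$ is not invariant under the map $(z_1,z_2)\mapsto(z_1,\bar z_2)$.
\end{corollary}

We do not characterise the Carleson measures for $H^p$.
These results show that a characterisation must depend on $p$, and that for $p=2$ it cannot be phrased in terms of the hyperbolic geometry of the two factors alone.
The reader may notice that part (2) is incompatible with the weak factorisation of $H^1(\D^2)$ stated in \cite{FL}, which would give $C_1(\mu)\lesssim C_2(\mu)$.
The proof in \cite{FL} is known to have a gap; see \cite[Section 2]{MPVZ}.

The paper is organised as follows.
Section 2 collects the background on Hardy spaces and martingales.

In Section 3, we adapt the method of Cowling, Lee, Li and Pipher \cite{CLLP}, which descends from \cite{CF}.
They cut a function into atoms along the level sets of its area function, treat the low atoms in $L^2$, and localise the high atoms to enlargements of the level sets by means of the strong maximal function.
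We do this with holomorphic atoms, and deduce that any gain over Chang's condition at $p=2$ persists for all smaller $p$.
This consequence is also accessible through the interpolation theory of \cite{Lin}.

In Section 4, we construct the measures.
As in Carleson's example (see also \cite{Tao}), we use rectangles of total area $1$ whose union is small; we describe them by a critical branching process.
The new ingredient is a branching rule whose Fourier transform lies almost entirely in the two mixed quadrants, and which holomorphic functions therefore hardly see.
A difference between holomorphic and antiholomorphic embeddings was known for operator-valued measures on the disc \cite{Ry}.

In Section 5, we estimate the embedding constants and prove Theorem \ref{thm:main}.
The upper bound comes from following a function along a size-biased line of descent, in the manner of \cite{LPP}.
The lower bound comes from testing on a single atom.

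We write $A\lesssim B$ when $A\le CB$ for a constant $C$ that depends only on the exponents involved.
We write $1_E$ for the indicator function of a set $E$, and $e(x)$ for $\exp(2\pi ix)$.

\section{Preliminaries}

\subsection{Hardy spaces}
Until the end of Section 5, we work on the bidisc.
We identify $F\in H^p$ with its boundary function, and $\|F\|_p$ is the $L^p(\T^2)$ quasinorm; see \cite{Ru}.
Polynomials are dense in $H^p$ and point evaluations are locally uniformly bounded.
Hence $C_p(\mu)$ may be computed with polynomials, and is finite when $\mu$ has compact support in $\D^2$.
Further, $C_p(\mu)$ is homogeneous, increasing and countably subadditive in $\mu$.

We write $\Pois f$ for the Poisson integral of $f$, and $\Pi$ for the Riesz projection onto the frequencies $m_1,m_2\ge0$, which is bounded on $L^p(\T^2)$ when $1<p<\infty$.
Set
\[
C_*(\mu):=\sup\Bigl\{\int|\Pois f|^2\wrt\mu\colon \|f\|_{L^2(\T^2)}\le1\Bigr\}.
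\]
By Chang's theorem, \eqref{eq:Chang} holds if and only if $C_*(\mu)$ is finite.

\begin{lemma}\label{lem:basic}
If $0<p<\infty$ and $k$ is a positive integer, then $C_{kp}(\mu)\le C_p(\mu)\le C_*(\mu)$.
If $1<q<p<\infty$, then $C_p(\mu)\lesssim C_q(\mu)$.
\end{lemma}

\begin{proof}
For the first inequality, test on $F^k$.
For the second, note that $|F|^{p/2}\le\Pois(|F|^{p/2})$ by subharmonicity in each variable.
For the third, choose $k$ such that $kq>p$, and interpolate the operator $\Pois\Pi$ between the exponents $q$ and $kq$.
\end{proof}

\subsection{Martingale inequalities}
We use the following results, for which see \cite{Bu}.
If $(\xi_j)$ is a martingale difference sequence for a filtration $(\mathcal F_j)$, then
\begin{align}
\Bigl\|\sum\xi_j\Bigr\|_p&\eqsim\Bigl\|\Bigl(\sum|\xi_j|^2\Bigr)^{1/2}\Bigr\|_p
&&(1<p<\infty),\label{eq:Burk}\\
\Bigl\|\sum\xi_j\Bigr\|_p^p&\lesssim\Bigl\|\sum \mathrm E(|\xi_j|^2\mid\mathcal F_{j-1})\Bigr\|_{p/2}^{p/2}+\sum\|\xi_j\|_p^p
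&&(2\le p<\infty).\label{eq:Ros}
\end{align}
The dual form of Doob's inequality states that, for nonnegative functions $g_j$,
\begin{equation}\label{eq:Doob}
\Bigl\|\sum \mathrm E(g_j\mid\mathcal F_{j})\Bigr\|_s\lesssim\Bigl\|\sum g_j\Bigr\|_s
\qquad(1\le s<\infty).
\end{equation}
Both \eqref{eq:Burk} and \eqref{eq:Doob} extend to the tensor product of two filtrations, with the sums taken over pairs of indices.
For \eqref{eq:Burk}, iterate with the help of Khintchine's inequality; for \eqref{eq:Doob}, apply Doob's inequality in each variable and dualise.
In particular, two-parameter martingale transforms with bounded coefficients are bounded on $L^p$ when $1<p<\infty$.

\subsection{Dyadic averages and the Poisson kernel}
On $\T$, let $\E_n$ be the averaging operator over dyadic arcs of length $2^{-n}$, and $P_\varrho$ be convolution with the Poisson kernel of radius $\varrho$.

\begin{lemma}\label{lem:scales}
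Let $n\ge0$ and $L\ge1$ be integers.
\begin{enumerate}
\item Let $\Sigma$ be the Fourier projection onto the frequencies $|k|\ge2^{n+L}$.
The operators $\E_n\Sigma$ and $\Sigma\E_n$ have norm $O(2^{-L/2})$ on $L^2(\T)$.
\item Let $\varrho=1-2^{-n}$.
The operator $P_\varrho(I-\E_{n+L})$ has norm $O(2^{-L})$ on $L^p(\T)$ when $1\le p\le\infty$, and the Poisson kernel has mass $O(2^{-L})$ in the region $|x|\ge2^{-n+L-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The average of $e(kx)$ over the $j$th arc is $s(k)e(kj2^{-n})$, where $|s(k)|\le2^n/|k|$.
Thus
\[
\|\E_n\Sigma g\|_2^2
=\sum_{a \bmod 2^n}\Bigl|\sum_{k\equiv a,\ |k|\ge2^{n+L}}s(k)\hat g(k)\Bigr|^2
\lesssim2^{-L}\|g\|_2^2
\]
by the Cauchy--Schwarz inequality, and $\Sigma\E_n$ is the adjoint operator.
The Poisson kernel is $O(2^n(1+2^n|x|)^{-2})$, and its derivative satisfies the same estimate with an extra factor $2^n$.
So the kernel of $P_\varrho(I-\E_{n+L})$ is $O(2^{n-L}(1+2^n|x-y|)^{-2})$, and (2) follows.
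\end{proof}

\section{The atomic decomposition}

Let $F$ be a polynomial that is divisible by $z_1z_2$.
For $y\in\T^2$ and $t\in(0,1]^2$, let $R(y,t)$ be the product of the open arcs with centres $y_i$ and lengths $t_i$, and set
\[
QF(y,t):=\sum_{m_1,m_2\ge1}t_1m_1t_2m_2\exp(-t\cdot m)\hat F(m)e(m\cdot y).
\]
The area function of $F$ is given by
\[
SF(x)^2:=\iint_{\{(y,t)\colon x\in R(y,t)\}}|QF(y,t)|^2\,\frac{\mathrm dy\wrt t}{(t_1t_2)^2}.
\]
This is a constant multiple of the integral of $|\partial_1\partial_2F|^2$ over a product of nontangential regions.
By the theorem of Gundy and Stein \cite{GS},
\begin{equation}\label{eq:GS}
\|SF\|_p\lesssim\|F\|_p\qquad(0<p<\infty).
\end{equation}
We write $M_s$ for the strong maximal operator on $\T^2$, which is bounded on $L^2$.
The next result follows the construction in \cite[Section 4]{CLLP}.

\begin{theorem}\label{thm:atoms}
Let $F$ be a nonzero polynomial divisible by $z_1z_2$, and $U_k:=\{SF>2^k\}$.
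Then $F$ is a finite sum $\sum_k a_k$ of functions in $z_1z_2H^2$, such that
\begin{enumerate}
\item $\|\sum_{k\in J}a_k\|_2^2\lesssim\sum_{k\in J}2^{2k}|U_k|$ for all $J\subseteq\Z$;
\item $\|a_k\|_r^r\lesssim2^{kr}|U_k|$ when $0<r\le1$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a Schwartz function $\varphi$ on $\R$ with integral $0$, put $A(\varphi)^2:=\int_\R|\hat\varphi(s)|^2\wrt s/|s|$, and write $\varphi_t$ for the periodisation of $t^{-1}\varphi(\cdot/t)$.
Given two such functions and a function $g$ on $\T^2\times(0,1]^2$, define
\[
\Lambda_{\varphi,\tilde\varphi}\,g:=\int_{(0,1]^2}(\varphi_{t_1}\otimes\tilde\varphi_{t_2})*g(\cdot,t)\,\frac{\mathrm dt}{t_1t_2}
\qquad\text{and}\qquad
\|g\|^2:=\iint|g|^2\,\frac{\mathrm dy\wrt t}{t_1t_2}.
\]
By Plancherel's theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:synthesis}
\|\Lambda_{\varphi,\tilde\varphi}\,g\|_2\le A(\varphi)A(\tilde\varphi)\|g\|.
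\end{equation}
Fix $\varphi$ such that $\hat\varphi$ is supported in $[1/2,1]$ and $\int\hat\varphi(s)\exp(-s)\wrt s=1$.
Comparing Fourier coefficients, we see that $F=\Lambda_{\varphi,\varphi}QF$.

Let $\mathcal B_k$ be the set of $(y,t)$ for which $R=R(y,t)$ satisfies
\[
|R\cap U_k|>|R|/2\ge|R\cap U_{k+1}|.
\]
Since $SF$ is continuous and positive, the sets $\mathcal B_k$ form a finite partition of $\T^2\times(0,1]^2$.
Put $g_k:=1_{\mathcal B_k}QF$ and $a_k:=\Lambda_{\varphi,\varphi}g_k$.
The support of $\hat\varphi$ ensures that $a_k\in z_1z_2H^2$.
If $(y,t)\in\mathcal B_k$, then $R(y,t)$ lies in $U_k^*:=\{M_s1_{U_k}>1/2\}$, and at least half of it lies outside $U_{k+1}$.
By Fubini's theorem,
\[
\|g_k\|^2\le2\int_{U_k^*\setminus U_{k+1}}(SF)^2\lesssim2^{2k}|U_k^*|\lesssim2^{2k}|U_k|.
\]
The $g_k$ have disjoint supports, so (1) follows from \eqref{eq:synthesis}.

To prove (2), write $\varphi=\eta'$, where $\eta$ is a Schwartz function.
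Take a smooth partition of unity $(\chi_j)_{j\ge0}$ on $\R$ with uniformly bounded derivatives, such that $\chi_j$ is supported where $|x|<2^{j-1}$ and, if $j\ge1$, where $|x|>2^{j-3}$.
Put $\varphi^{j}:=(\eta\chi_j)'$.
Then $A(\varphi^j)=O(2^{-jM})$ for every $M$, and $a_k$ is the sum of the functions $a_{k,j}:=\Lambda_{\varphi^{j_1},\varphi^{j_2}}g_k$, where $j_1,j_2\ge0$.
Write $|j|:=j_1+j_2$.
The function $a_{k,j}$ vanishes off the union of the rectangles obtained by dilating the sides of $R(y,t)$ by $2^{j_1}$ and $2^{j_2}$, where $(y,t)\in\mathcal B_k$.
On this union $M_s1_{U_k}>2^{-|j|-1}$, so its measure is $O(4^{|j|}|U_k|)$.
By H\"older's inequality and \eqref{eq:synthesis},
\[
\|a_{k,j}\|_r^r\lesssim\bigl(4^{|j|}|U_k|\bigr)^{1-r/2}\bigl(2^{-|j|M}2^k|U_k|^{1/2}\bigr)^r .
\]
We take $M>2/r$ and sum over $j$.
\end{proof}

\begin{corollary}\label{cor:interp}
Suppose that $0<r\le1$ and $r<p<2$, and let $\theta:=(p-r)/(2-r)$.
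Then
\[
C_p(\mu)\lesssim C_2(\mu)^\theta C_r(\mu)^{1-\theta}.
\]
\end{corollary}

\begin{proof}
We may assume that $C_2:=C_2(\mu)$ and $C_r:=C_r(\mu)$ are finite and nonzero.
Given a nonzero polynomial $F$, decompose $z_1z_2F$ by Theorem \ref{thm:atoms} and divide the atoms by $z_1z_2$; this does not change their norms.
For $\kappa,\lambda>0$, we separate the atoms for which $2^k\le\kappa\lambda$ from the others, and obtain
\[
\mu\{|F|>2\lambda\}
\lesssim\frac{C_2}{\lambda^2}\sum_{2^k\le\kappa\lambda}2^{2k}|U_k|
+\frac{C_r}{\lambda^r}\sum_{2^k>\kappa\lambda}2^{kr}|U_k|.
\]
Multiply by $\lambda^{p-1}$, integrate, and use \eqref{eq:GS}:
\[
\int|F|^p\wrt\mu\lesssim(C_2\kappa^{2-p}+C_r\kappa^{r-p})\sum_k2^{kp}|U_k|
\lesssim(C_2\kappa^{2-p}+C_r\kappa^{r-p})\|F\|_p^p .
\]
Now choose $\kappa$ such that $\kappa^{2-r}=C_r/C_2$.
\end{proof}

\begin{corollary}\label{cor:monotone}
If $0<q<p<\infty$, then $C_p(\mu)\lesssim C_q(\mu)$.
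\end{corollary}

\begin{proof}
By Lemma \ref{lem:basic}, we may suppose that $q\le1$.
Then $1<kq\le2$ for some integer $k$, and the same lemma gives the result when $p\ge2$.
When $p<2$, apply Corollary \ref{cor:interp} with $r=q$.
\end{proof}

\section{The construction of the measures}

The construction involves three positive integers, $K$, $N$ and $L$, which will be chosen in this order, with $L\ge K$.
We write $o(1)$ for a quantity that tends to $0$ as $L\to\infty$ when $K$, $N$ and the exponents are fixed.
Such quantities never depend on the function $f$ being estimated.

\subsection{The branching rule}
Define $b\colon\T^2\to\{\pm1\}$ by setting $b(x)=1$ exactly when $\lfloor2^Kx_1\rfloor-\lfloor2^Kx_2\rfloor$ is congruent modulo $2^K$ to one of $0,\dots,2^{K-1}-1$.
Then $b$ has integral $0$ in each variable separately, so $\hat b(m)=0$ when $m_1m_2=0$.
Let $b^-$ be the part of the Fourier series of $b$ where $m_1,m_2<0$, and put
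\[
\eps:=\|b^-\|_2 .
\]

\begin{lemma}\label{lem:eps}
We have $0<\eps\lesssim2^{-K/2}$.
\end{lemma}

\begin{proof}
Outside a set of measure $O(2^{-K})$, the function $b$ agrees with $\operatorname{sgn}\sin2\pi(x_1-x_2)$, whose spectrum lies in the line $m_1+m_2=0$.
This gives the upper bound.
Since $b$ is constant on dyadic squares of side $2^{-K}$, the function $m_1m_2\hat b(m)$ has period $2^K$ in each variable.
It is not identically zero, so it does not vanish on the whole quadrant $m_1,m_2<0$.
\end{proof}

\subsection{The tree}
Let $\mathcal T$ be the binary tree of depth $N$ with root $o$.
We write $|u|$ for the depth of a node $u$, $\pi u$ for its parent, and $v\preceq u$ when $v$ lies on the path from $o$ to $u$, endpoints included.
The letter $\ell$ always denotes a leaf.

Let $\le_1$ and $\le_2$ be the two depth-first orders on $\mathcal T$.
In both, a node precedes its descendants; in $\le_1$, the left subtree of each node precedes its right subtree, while in $\le_2$ the opposite holds.
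Then
\begin{equation}\label{eq:orders}
v\preceq u\iff v\le_1u\text{ and }v\le_2u .
\end{equation}

We give each node other than $o$ a block of $4L$ binary digits of $x_i$, and arrange the blocks in the order $\le_i$.
More precisely, if $u$ is the $j$th such node in this order, then we put $n_i(u):=4L(j-1)$ and define operators in the variable $x_i$ by
\[
E^i_u:=\E_{n_i(u)+4L}
\qquad\text{and}\qquad
\Delta^i_u:=\E_{n_i(u)+4L}-\E_{n_i(u)} .
\]
We also put $E^i_o:=\Delta^i_o:=\E_0$.
Thus $E_u^i=\sum_{v\le_iu}\Delta^i_v$.
Let $E_u:=E^1_uE^2_u$, which is the conditional expectation for a $\sigma$-algebra that we call $\mathcal G_u$, and let $\Delta_u:=\Delta^1_u\Delta^2_u$.

For a function $g$ on $\T^2$ and $u\ne o$, set
\[
g_u(x):=g\bigl(2^{n_1(u)+L}x_1,\,2^{n_2(u)+L}x_2\bigr).
\]
We call $g$ \emph{admissible} if it is constant on dyadic squares of side $2^{-L}$ and has integral $0$ in each variable.
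In this case, $g_u$ depends only on the digits of $x_i$ in positions $n_i(u)+L+1$ to $n_i(u)+2L$.
If moreover $c$ is $\mathcal G_{\pi u}$-measurable, then $cg_u=\Delta_u(cg_u)$, and so, by \eqref{eq:orders},
\begin{equation}\label{eq:visible}
E_v(cg_u)=
\begin{cases}cg_u&\text{if }u\preceq v,\\0&\text{otherwise.}\end{cases}
\end{equation}

The function $b$ is admissible.
The $b_u$ are independent symmetric signs, and they remain so when either one of $x_1$ and $x_2$ is held fixed.
Define
\[
\alpha_u:=\prod_{o\ne v\preceq u}\frac{1+b_v}2
\qquad\text{and}\qquad
Z_n:=\sum_{|u|=n}\alpha_u .
\]
Then $\alpha_u$ is the indicator function of a $\mathcal G_u$-measurable set of measure $2^{-|u|}$, and $(Z_n)$ is a critical branching process.
The following facts are standard.

\begin{lemma}\label{lem:GW}
We have $|\{Z_n>0\}|\le4/(n+4)$, and $\int Z_n^s\lesssim(n+1)^{s-1}$ when $s\ge1$.
\end{lemma}

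\begin{proof}
The law of $Z_{n+1}$ is that of $\zeta Z_n+\zeta'Z_n'$, where the four variables are independent, $Z_n'$ is a copy of $Z_n$, and $\zeta$ and $\zeta'$ are uniform on $\{0,1\}$.
So $\sigma_n:=|\{Z_n>0\}|$ satisfies $\sigma_{n+1}=\sigma_n-\sigma_n^2/4$, whence $1/\sigma_{n+1}\ge1/\sigma_n+1/4$.
For positive integers $s$,
\[
\int Z_{n+1}^s=\int Z_n^s+\frac14\sum_{0<j<s}\binom sj\int Z_n^j\int Z_n^{s-j},
\]
and the second estimate follows by induction on $s$.
H\"older's inequality extends it to real $s$.
\end{proof}

\subsection{The measure}
Let $\Prob$ be the probability measure $\alpha_\ell(x)\wrt x$ on the set of pairs $(\ell,x)$, and $\Exp$ its expectation.
Let $u_n$ be the ancestor of $\ell$ of depth $n$.
If $|u|=n$ and $g$ is $\mathcal G_u$-measurable, then
\begin{equation}\label{eq:spine}
\Exp\bigl(1_{\{u_n=u\}}g\bigr)=\sum_{\ell\succeq u}\int\alpha_\ell\,g=\int\alpha_u\,g ,
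\end{equation}
because the signs attached to the proper descendants of $u$ are independent of $\mathcal G_u$.

By a \emph{cell} of the leaf $\ell$, we mean a dyadic rectangle with side lengths $2^{-n_i(\ell)-2L}$.
The function $\alpha_\ell$ is constant on each cell.
Shrink each cell about its centre by the factor $1/2$, and let $W_\ell$ be the union of the resulting rectangles.
Put $\varrho_i(\ell):=1-2^{-n_i(\ell)-3L}$, and define a compactly supported measure $\mu=\mu_{K,N,L}$ on $\D^2$ by
\[
\int h\wrt\mu:=\sum_\ell\int_{W_\ell}\alpha_\ell(x)\,h\bigl(\varrho_1(\ell)e(x_1),\varrho_2(\ell)e(x_2)\bigr)\wrt x .
\]
Write $P_\ell:=P_{\varrho_1(\ell)}\otimes P_{\varrho_2(\ell)}$.
By Lemma \ref{lem:scales}(2),
\begin{equation}\label{eq:PE}
\|P_\ell f-P_\ell E_\ell f\|_p\le o(1)\|f\|_p\qquad(1\le p\le\infty),
\end{equation}
and the kernel of $P_\ell$ has mass $o(1)$ on the set of $y$ such that $|y_i|\ge2^{-n_i(\ell)-2L-2}$ for some $i$.
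A point of $W_\ell$ and a point of another cell always differ by such a $y$.
Consequently,
\begin{equation}\label{eq:local}
P_\ell(\alpha_\ell1_{W_\ell})\le\alpha_\ell+o(1)\ \text{ on }\T^2
\qquad\text{and}\qquad
|P_\ell g-g|\le o(1)\|g\|_\infty\ \text{ on }W_\ell
\end{equation}
for all $g$ that are constant on cells.

\begin{lemma}\label{lem:transfer}
If $1\le p<\infty$ and $f\in L^p(\T^2)$, then
\[
\int|\Pois f|^p\wrt\mu\lesssim\Exp|E_\ell f|^p+o(1)\|f\|_p^p .
\]
\end{lemma}

\begin{proof}
The left side is $\sum_\ell\int_{W_\ell}\alpha_\ell|P_\ell f|^p$.
By \eqref{eq:PE}, we may replace $f$ by $E_\ell f$ in each term.
By Jensen's inequality and the symmetry of $P_\ell$,
\[
\int_{W_\ell}\alpha_\ell|P_\ell E_\ell f|^p\le\int P_\ell(\alpha_\ell1_{W_\ell})\,|E_\ell f|^p,
\]
and we apply \eqref{eq:local}.
\end{proof}

\subsection{A square function estimate}
For $u\ne o$, put $d_u:=E_u-E_{\pi u}$.
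The operators $d_u$ are far from orthogonal, but the weights $\alpha_u$ compensate for their overlap.

\begin{proposition}\label{prop:square}
If $2\le p<\infty$ and $f\in L^p(\T^2)$, then
\[
\Bigl\|\Bigl(\sum_{u\ne o}\alpha_u|d_uf|^2\Bigr)^{1/2}\Bigr\|_p\lesssim\|f\|_p .
\]
\end{proposition}

\begin{proof}
Let $J^i_u:=\{v\colon\pi u<_iv\le_iu\}$ and $J_o^i:=\{o\}$, and put $D^i_u:=\sum_{v\in J^i_u}\Delta^i_v$.
Then $E^i_u=\sum_{v\preceq u}D^i_v$, and so
\[
d_u=\sum_{t=0}^{|u|}D^1_uD^2_{\pi^tu}+\sum_{t=1}^{|u|}D^1_{\pi^tu}D^2_u .
\]
Define the $\ell^2$-valued operator $A_tf:=(\alpha_uD^1_uD^2_{\pi^tu}f)_u$, where $|u|\ge\max\{t,1\}$.
By symmetry, it is enough to show that the norm of $A_t$ on $L^p$ decays geometrically in $t$.

We claim that, given $t$ and nodes $v$ and $w$, there are at most two nodes $u\neq o$ such that $v\in J^1_u$ and $w\in J^2_{\pi^tu}$.
Suppose that $t=0$.
If $u$ is a left child, then $J^1_u=\{u\}$, and if $u$ is a right child, then $J^2_u=\{u\}$; so $u$ is $v$ or $w$.
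Suppose that $t\ge1$.
Every element of $J^1_u$ is a descendant of $\pi u$, so $\pi u$ and $\pi^tu$ lie on the path to $v$.
The sets $J^2_a$ are pairwise disjoint as $a$ runs along this path, so $w$ determines $\pi^tu$.
This determines the depth of $\pi u$, and hence $\pi u$ itself, which proves the claim.

It follows that, for any choice of signs, $\sum_u\pm D^1_uD^2_{\pi^tu}$ is a two-parameter martingale transform with coefficients bounded by $2$.
By Khintchine's inequality,
\begin{equation}\label{eq:LP}
\Bigl\|\Bigl(\sum_u|D^1_uD^2_{\pi^tu}f|^2\Bigr)^{1/2}\Bigr\|_s\lesssim\|f\|_s\qquad(1<s<\infty),
\end{equation}
uniformly in $t$.
In particular, the $A_t$ are uniformly bounded on $L^s$.

Next, $D^1_uD^2_{\pi^tu}f$ depends only on $x_1$ and on the digits of $x_2$ up to the end of the block of $\pi^tu$.
Given these, the $t$ signs $b_u,b_{\pi u},\dots,b_{\pi^{t-1}u}$ are independent and symmetric.
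Hence
\[
\int\alpha_u|D^1_uD^2_{\pi^tu}f|^2\le2^{-t}\int|D^1_uD^2_{\pi^tu}f|^2 .
\]
By \eqref{eq:LP}, the norm of $A_t$ on $L^2$ is $O(2^{-t/2})$.
Interpolation between $2$ and some $s>p$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Upper bounds}
We begin with the one step that uses holomorphy.
Let $\beta$ be the function obtained by averaging $b^-$ over dyadic squares of side $2^{-L}$.
Then $\beta$ is admissible, $\|\beta\|_2\le\eps$, and $\|b^--\beta\|_2=o(1)$.

\begin{lemma}\label{lem:blind}
If $2\le p<\infty$, $f\in H^p$ and $u\ne o$, then
\[
\|E_{\pi u}((b-\beta)_uf)\|_p\le o(1)\|f\|_p .
\]
\end{lemma}

\begin{proof}
For all $g\in L^2(\T^2)$, periodicity gives $E_{\pi u}|g_u|^2=\|g\|_2^2$.
By the conditional Cauchy--Schwarz inequality, $\|E_{\pi u}(g_uf)\|_p\le\|g\|_2\|f\|_p$.
We may therefore replace $b-\beta$ by $b-b^-$, and then by a finite partial sum of its Fourier series.
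Each frequency $m$ of $b-b^-$ has $m_1\ge1$ or $m_2\ge1$.
So it suffices to treat a fixed character $g(x)=e(m\cdot x)$, where, say, $m_1\ge1$.

For any $h\in L^2$, the frequencies of $g_u\Pi h$ in the first variable are at least $2^{n_1(u)+L}$.
Also, $E_{\pi u}=E_{\pi u}\E_{n_1(u)}$, where $\E_{n_1(u)}$ acts in the first variable.
By Lemma \ref{lem:scales}(1), the operator $h\mapsto E_{\pi u}(g_u\Pi h)$ has norm $O(2^{-L/2})$ on $L^2$.
It has norm $O(1)$ on $L^s$ when $p<s<\infty$, so its norm on $L^p$ is $o(1)$.
\end{proof}

\begin{proposition}\label{prop:upper}
Let $2\le p<\infty$.
If $L$ is sufficiently large, then
\[
C_*(\mu)\lesssim N\qquad\text{and}\qquad C_p(\mu)\lesssim1+N\eps^p .
\]
\end{proposition}

\begin{proof}
Take $f\in L^p(\T^2)$.
Let $\mathcal H_n$ be the $\sigma$-algebra generated by the events $\{u_n=u,\ x\in B\}$, where $|u|=n$ and $B\in\mathcal G_u$.
These $\sigma$-algebras increase with $n$.
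Define
\[
X_n:=E_{u_n}f(x),\qquad \xi_n:=X_n-X_{n-1}=d_{u_n}f(x),\qquad Y_n:=\Exp(\xi_n\mid\mathcal H_{n-1}).
\]
Thus $X_N=E_\ell f$ and $|X_0|\le\|f\|_p$.

First we estimate the quadratic variation.
We use the inequality $(\sum c_n)^s\le s\sum_nc_n(\sum_{m\le n}c_m)^{s-1}$, valid when $s\ge1$ and all $c_n\ge0$, followed by \eqref{eq:spine}.
Since $\alpha_v\ge\alpha_u$ when $v\preceq u$, Proposition \ref{prop:square} gives
\begin{equation}\label{eq:QV}
\begin{aligned}
\Exp\Bigl(\sum_n|\xi_n|^2\Bigr)^{p/2}
&\lesssim\sum_{u\ne o}\int\alpha_u|d_uf|^2\Bigl(\sum_{o\ne v\preceq u}|d_vf|^2\Bigr)^{p/2-1}\\
&\le\int\Bigl(\sum_{u\ne o}\alpha_u|d_uf|^2\Bigr)^{p/2}\lesssim\|f\|_p^p .
\end{aligned}
\end{equation}
When $p=2$, this and the Cauchy--Schwarz inequality show that $\Exp|X_N|^2\lesssim N\|f\|_2^2$.
Interpolating with the trivial bound for $p=\infty$, we obtain
\begin{equation}\label{eq:harm}
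\Exp|E_\ell f|^p\lesssim N\|f\|_p^p\qquad\forall f\in L^p(\T^2).
\end{equation}
By Lemma \ref{lem:transfer}, $C_*(\mu)\lesssim N$.

Next, $(\xi_n-Y_n)$ is a martingale difference sequence, and $|Y_n|^2\le\Exp(|\xi_n|^2\mid\mathcal H_{n-1})$.
By \eqref{eq:Burk}, \eqref{eq:Doob} and \eqref{eq:QV},
\begin{equation}\label{eq:mart}
\|X_N\|_{L^p(\Prob)}\lesssim\|f\|_p+\Bigl\|\sum_nY_n\Bigr\|_{L^p(\Prob)} .
\end{equation}

It remains to estimate the drift $\sum Y_n$ when $f\in H^p$.
Let $|v|=n-1$.
If $u$ is a child of $v$, then $\alpha_u=\alpha_v(1+b_u)/2$, while $E_vd_uf=0$ and $E_v(b_ud_uf)=E_v(b_uf)$.
Hence, by \eqref{eq:spine},
\[
Y_n=\frac12\sum_{u\colon\pi u=v}E_v(b_uf)\qquad\text{on }\{u_{n-1}=v\}.
\]
By Lemma \ref{lem:blind}, replacing $b$ by $\beta$ here changes $\sum Y_n$ by at most $o(1)\|f\|_p$ in $L^p(\Prob)$.
Since $c\beta_u=\Delta_u(c\beta_u)$ for all $\mathcal G_v$-measurable $c$,
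\[
|E_v(\beta_uf)|=|E_v(\beta_u\Delta_uf)|\le\eps\,(E_v|\Delta_uf|^2)^{1/2}.
\]
Put $\Gamma_v:=\sum_{u\colon\pi u=v}(E_v|\Delta_uf|^2)^{1/2}$.
We have shown that
\begin{equation}\label{eq:drift}
\Bigl\|\sum_nY_n\Bigr\|_{L^p(\Prob)}\le\eps\,\Bigl\|\sum_{n=1}^N\Gamma_{u_{n-1}}\Bigr\|_{L^p(\Prob)}+o(1)\|f\|_p .
\end{equation}

To estimate the last sum, we realise it as the average of an auxiliary function.
Let $h:=\sum_{u\ne o}\Gamma_{\pi u}b_u$.
Almost surely, $b_{u_n}=1$ for all $n$, so $E_\ell h=\sum_n\Gamma_{u_{n-1}}$ by \eqref{eq:visible}.
The nonzero two-parameter martingale differences of $h$ are the functions $\Gamma_{\pi u}b_u$.
By the two-parameter forms of \eqref{eq:Burk} and \eqref{eq:Doob},
\[
\|h\|_p^2\lesssim\Bigl\|\sum_{u\ne o}E_{\pi u}|\Delta_uf|^2\Bigr\|_{p/2}
\lesssim\Bigl\|\sum_{u\ne o}|\Delta_uf|^2\Bigr\|_{p/2}\lesssim\|f\|_p^2 .
\]
We apply \eqref{eq:harm} to $h$, and find that the right side of \eqref{eq:drift} is at most a constant multiple of $(\eps N^{1/p}+o(1))\|f\|_p$.
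The result now follows from \eqref{eq:mart} and Lemma \ref{lem:transfer}.
\end{proof}

\subsection{Lower bounds}

\begin{proposition}\label{prop:lower}
Let $0<q<\infty$.
If $N$ is even and sufficiently large in terms of $K$ and $q$, and $L$ is sufficiently large, then
\[
C_q(\mu)\gtrsim N\eps^q .
\]
\end{proposition}

\begin{proof}
Let $\phi$ be a partial sum of the Fourier series of $\overline{b^-}/\eps$, chosen so that $\int\phi b\ge\eps/2$.
Then $\|\phi\|_2\le1$, all frequencies of $\phi$ satisfy $m_1,m_2\ge1$, and $\phi$ depends only on $K$.
Let $\psi$ be obtained by averaging $\phi$ over dyadic squares of side $2^{-L}$.
Then $\psi$ is admissible, $\|\psi\|_2\le1$, $\|\psi-\phi\|_\infty=o(1)$ and $\int\psi b=\int\phi b$.
Define
\[
G:=\sum_{N/2<|u|\le N}\alpha_{\pi u}\psi_u\qquad\text{and}\qquad F:=\Pi G .
\]
Note that $\|G\|_\infty$ is bounded independently of $L$.

We first show that
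\begin{equation}\label{eq:Gnorm}
\|G\|_q^q\lesssim N^{q-1}.
\end{equation}
When the nodes are listed in order of depth, the terms of $G$ form a martingale difference sequence.
Since $\int Z_n=1$, it follows that $\|G\|_2^2\le N$.
Further, $G$ vanishes off $\{Z_{N/2}>0\}$, which has measure at most $8/N$ by Lemma \ref{lem:GW}.
If $q\le2$, then \eqref{eq:Gnorm} follows by H\"older's inequality.
If $q>2$, then \eqref{eq:Ros} and Lemma \ref{lem:GW} give
\[
\|G\|_q^q\lesssim\Bigl\|\sum_{n<N}Z_n\Bigr\|_{q/2}^{q/2}+N\|\phi\|_\infty^q\lesssim N^{q-1}+N\|\phi\|_\infty^q ,
\]
which implies \eqref{eq:Gnorm} when $N$ is large.

Next we show that $G$ is almost holomorphic.
Let $g$ be one of the characters in $\phi$.
The function $(I-\Pi)(\alpha_{\pi u}g_u)$ involves only those Fourier coefficients $\hat\alpha_{\pi u}(k)$ for which $k_i<-2^{n_i(u)+L}$ for some $i$.
As $\alpha_{\pi u}$ is fixed by $\E_{n_i(u)}$ in the variable $x_i$, this function has $L^2$ norm $o(1)$, by Lemma \ref{lem:scales}(1).
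Hence $\|F-G\|_2=o(1)$.
For every finite $s$, the norm $\|F-G\|_s$ is bounded independently of $L$, so $\|F-G\|_q=o(1)$.
Thus $F\in H^q$ and $\|F\|_q^q\lesssim N^{q-1}$ when $L$ is large.

Finally, we show that $F$ is large on a fixed proportion of $\mu$.
By \eqref{eq:visible}, $E_\ell G$ is constant on the cells of $\ell$, and $\Prob$-almost surely
\[
E_\ell G=\sum_{N/2<n\le N}\psi_{u_n}.
\]
Given $\ell$, the point $x$ has density $\prod_n(1+b_{u_n})$.
So the terms of this sum are independent, with mean $\int\psi b\ge\eps/2$ and variance at most $2$.
If $N\ge128\eps^{-2}$, then Chebyshev's inequality gives
\[
\Prob\{|E_\ell G|\ge N\eps/8\}\ge1/2 .
\]
The set $W_\ell$ occupies a quarter of each cell, so the intersection of this event with $\{x\in W_\ell\}$ has probability at least $1/8$.
By \eqref{eq:PE} and \eqref{eq:local}, the norm of $P_\ell F-E_\ell G$ in $L^2(W_\ell)$ is $o(1)$.
Therefore
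\[
\mu\{|F|\ge N\eps/16\}\ge1/8-o(1).
\]
We conclude that $C_q(\mu)\gtrsim(N\eps)^q/N^{q-1}=N\eps^q$.
\end{proof}

\subsection{Completion of the proof}

\begin{proposition}\label{prop:gap}
Let $0<q<p<\infty$.
Then $C_q(\nu)/C_p(\nu)$ is unbounded as $\nu$ ranges over the nonzero measures with compact support in $\D^2$.
\end{proposition}

\begin{proof}
Take $\nu=\mu_{K,N,L}$, where $N\ge\eps^{-\max\{p,2\}}$ and $N$ and $L$ are large enough for Propositions \ref{prop:upper} and \ref{prop:lower} to apply.
If $p\ge2$, then $C_p(\nu)\lesssim N\eps^p$.
If $p<2$, fix $r\in(0,1]$ so small that $r<p$ and $2\theta>q$, where $\theta=(p-r)/(2-r)$.
Then $C_2(\nu)\lesssim N\eps^2$ and $C_r(\nu)\le C_*(\nu)\lesssim N$, so $C_p(\nu)\lesssim N\eps^{2\theta}$ by Corollary \ref{cor:interp}.
In both cases,
\[
C_q(\nu)/C_p(\nu)\gtrsim\eps^{-\delta}
\]
for some positive $\delta$ that depends only on $p$ and $q$.
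Let $K\to\infty$ and use Lemma \ref{lem:eps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $n=2$.
In each case, we take a sum $\sum_{k\ge1}\nu_k$ of scalar multiples of measures provided by Proposition \ref{prop:gap}.
Recall that $C_p(\nu_k)$ is finite for all $p$ and $k$.

For (1), choose $\nu_k$ such that $C_{2^{-k}}(\nu_k)\le2^{-k}$ and $C_{2^{-k-1}}(\nu_k)\ge k$, and let $\mu$ be their sum.
By Lemma \ref{lem:basic}, $C_{2^{-j}}(\nu_k)\le2^{-k}$ when $k\ge j$.
Hence $C_{2^{-j}}(\mu)$ is finite for all $j$; in particular, $\mu$ is a finite measure.
By Corollary \ref{cor:monotone}, $C_p(\mu)$ is finite for all $p$.
However, $C_*(\mu)\ge C_*(\nu_k)\ge k$ for all $k$, so \eqref{eq:Chang} fails.

For (2), let $q_k$ increase and $p_k$ decrease strictly to $p_0$.
By Proposition \ref{prop:gap} and Corollary \ref{cor:monotone}, there are measures $\nu_k$ and $\nu_k'$ such that, whenever $1\le j\le k$,
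\[
C_{p_0}(\nu_k)\le2^{-k},\qquad C_{q_j}(\nu_k)\ge k,\qquad
C_{p_j}(\nu'_k)\le2^{-k},\qquad C_{p_0}(\nu'_k)\ge k .
\]
Let $\mu:=\sum\nu_k$ and $\mu':=\sum\nu_k'$.
Then $C_{p_0}(\mu)$ and all $C_{p_j}(\mu')$ are finite, while all $C_{q_j}(\mu)$ and $C_{p_0}(\mu')$ are infinite.
Corollary \ref{cor:monotone} gives the assertion.

If $n>2$, take the product of each of these measures with the point mass at the origin of $\D^{n-2}$.
Restriction to $\D^2\times\{0\}$ is contractive on $H^p$ and on Poisson integrals of $L^2$ functions, and it has an isometric right inverse.
So the constants $C_p$ and $C_*$ do not change.
Chang's condition on $\D^n$ again implies that $C_*$ is finite, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reflection}]
Every $f\in L^2(\T^2)$ is an orthogonal sum of four functions whose Poisson integrals have the form $F(z_1,z_2)$ or $F(z_1,\bar z_2)$, with $F\in H^2$, or are complex conjugates of such functions.
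If both $\mu$ and its reflection are Carleson measures for $H^2$, then $C_*(\mu)$ is therefore finite.
So the reflection of the measure in Theorem \ref{thm:main}(1) is not a Carleson measure for $H^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bu}
D. L. Burkholder, Distribution function inequalities for martingales, \emph{Ann. Probab.} \textbf{1} (1973), 19--42.

\bibitem{Ca1}
L. Carleson, Interpolations by bounded analytic functions and the corona problem, \emph{Ann. of Math.} \textbf{76} (1962), 547--559.

\bibitem{Ca2}
L. Carleson, A counterexample for measures bounded on $H^p$ for the bi-disc, Mittag-Leffler Report No. 7, 1974.

\bibitem{CDH}
N. Chalmoukis, A. Dayan and M. Hartz, Simply interpolating and Carleson sequences for Hardy spaces in the polydisc, preprint.

\bibitem{Ch}
S.-Y. A. Chang, Carleson measure on the bi-disc, \emph{Ann. of Math.} \textbf{109} (1979), 613--620.

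\bibitem{CF}
S.-Y. A. Chang and R. Fefferman, The Calder\'on--Zygmund decomposition on product domains, \emph{Amer. J. Math.} \textbf{104} (1982), 455--468.

\bibitem{CLLP}
M. G. Cowling, M.-Y. Lee, J. Li and J. Pipher, An endpoint estimate for product singular integral operators on stratified Lie groups, arXiv:2312.15920.

\bibitem{Fe}
R. Fefferman, Bounded mean oscillation on the polydisk, \emph{Ann. of Math.} \textbf{110} (1979), 395--406.

\bibitem{FL}
S. H. Ferguson and M. T. Lacey, A characterization of product BMO by commutators, \emph{Acta Math.} \textbf{189} (2002), 143--160.

\bibitem{GS}
R. F. Gundy and E. M. Stein, $H^p$ theory for the poly-disc, \emph{Proc. Nat. Acad. Sci. U.S.A.} \textbf{76} (1979), 1026--1029.

\bibitem{Lin}
K.-C. Lin, Interpolation between Hardy spaces on the bidisc, \emph{Studia Math.} \textbf{84} (1986), 89--96.

\bibitem{LPP}
R. Lyons, R. Pemantle and Y. Peres, Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes, \emph{Ann. Probab.} \textbf{23} (1995), 1125--1138.

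\bibitem{MPVZ}
P. Mozolyako, G. Psaromiligkos, A. Volberg and P. Zorin-Kranich, Carleson embedding on tri-tree and on tri-disc, arXiv:2001.02373.

\bibitem{PP}
M. Paparizos and G. Psaromiligkos, Weighted Carleson embedding on product of trees in general dimension, arXiv:2611.29082.

\bibitem{Ru}
W. Rudin, \emph{Function Theory in Polydiscs}, Benjamin, New York, 1969.

\bibitem{Ry}
E. Rydhe, Vectorial Hankel operators, Carleson embeddings, and notions of BMOA, \emph{Geom. Funct. Anal.} \textbf{27} (2017), 427--451.

\bibitem{Tao}
T. Tao, Dyadic product $H^1$, BMO, and Carleson's counterexample, expository note.

\end{thebibliography}

\end{document}
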